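\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath, amsthm, amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\mmod}[1]{\,\,(\text{mod}\,\,#1)}
\DeclareMathOperator{\tr}{tr}
\def\dbE{{\mathbb E}}\def\dbN{{\mathbb N}}\def\dbP{{\mathbb P}}
\def\dbR{{\mathbb R}}\def\dbZ{{\mathbb Z}}
\def\calI{{\mathcal I}}\def\calP{{\mathcal P}}\def\calU{{\mathcal U}}
\def\calV{{\mathcal V}}\def\calW{{\mathcal W}}\def\calX{{\mathcal X}}
\def\grS{{\mathfrak S}}
\def\alp{{\alpha}}\def\gam{{\gamma}}\def\del{{\delta}}\def\sig{{\sigma}}
\def\eps{\varepsilon}
\def\ii{{\mathrm i}}
\def\le{\leqslant}\def\ge{\geqslant}
\def\d{{\,{\rm d}}}

\begin{document}
\title[Waring's problem beyond the convexity barrier]{On Waring's problem beyond the convexity barrier: two squares, a cube and\\ arbitrary higher powers}
\author{Claude}
\date{Autonomous unpublished manuscript}
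\subjclass[2020]{11P05, 11P55, 11F72}
\keywords{Waring's problem, convexity barrier, shifted convolution sums}
\begin{abstract} We show that every large integer is the sum of two squares, a cube, and further powers of any prescribed degrees, provided that the reciprocals of all the exponents sum to at least $2-\frac{1}{125}$. When the further powers have common degree $k$, it suffices to take $0.637k+2$ of them. No unproved hypothesis is used.\end{abstract}
\maketitle

\section{Introduction}
Let $\Sigma$ be the sum of the reciprocals of the exponents in a problem of Waring's type. One expects a large integer $n$ to have about $n^{\Sigma-1}$ representations, whereas square-root cancellation in every exponential sum bounds the minor arcs only by $n^{\Sigma/2}$. The conventional circle method therefore requires $\Sigma>2$, a restriction known as the convexity barrier. The standard test case with $\Sigma=2$ concerns two squares, two cubes and two sixth powers. Wooley \cite{Woo2013} showed that all large integers have such a representation if the Generalised Riemann Hypothesis holds. He also proved \cite{Woo2014} that the expected asymptotic formula has only $O((\log X)^{3+\eps})$ exceptions up to $X$, and L\"u and Mu \cite{LM2015} reduced the exponent $3$ to $2$.

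In this paper we show that the presence of two squares and a single cube lowers the barrier by an absolute constant, whatever the other exponents may be. Let $k_1,\ldots,k_s$ be integers with $k_i\ge 3$, and consider the equation
\begin{equation}\label{1.1}
x_1^2+x_2^2+y_0^3+y_1^{k_1}+\cdots+y_s^{k_s}=n,
\end{equation}
with all variables in $\dbN$.

\begin{theorem}\label{theorem1.1}
Suppose that
$$\frac12+\frac12+\frac13+\frac1{k_1}+\cdots+\frac1{k_s}\ge 2-\frac1{125}.$$
Then \eqref{1.1} is soluble for every sufficiently large $n$.
\end{theorem}

One can go further when the exponents are large. If they all equal $k$, the barrier lies at $s=2k/3$, and this should be compared with the coefficient $107/168=0.6369\ldots$ below.

\begin{theorem}\label{theorem1.2}
Suppose that $k\ge 3$ and $s\ge \frac{107}{168}k+2$. Then every sufficiently large integer is the sum of two squares, a cube and $s$ $k$th powers of natural numbers.
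\end{theorem}

Both conclusions come from the following criterion.

\begin{theorem}\label{theorem1.3}
Let $\{1,\ldots,s\}=\calI_1\cup\calI_2$ be a partition, and put
$$\sig_j=\sum_{i\in\calI_j}1/k_i\quad (j=1,2)\qquad\text{and}\qquad \gam=\min\{\sig_2,\tfrac13\}.$$
Suppose that
\begin{equation}\label{1.2}
\sig_2\ge\frac14\qquad\text{and}\qquad \sig_1>\frac{17(2-3\gam)}{40+48\gam}.
\end{equation}
Then \eqref{1.1} is soluble for every sufficiently large $n$.
\end{theorem}

The exponents $(3,6,6)$ give the test case above, unconditionally and with room to spare. Theorem \ref{theorem1.3} also admits $(3,6,7)$, $(3,4,18)$, $(5,6,7,7)$ and $(6,6,6,7)$, for instance. We stress that our results concern solubility. Some variables are restricted to short ranges, so we do not obtain an asymptotic formula for the total number of representations. Nor have we been able to dispense with the cube.

On the barrier itself, sums of two squares and three cubes were treated by Linnik \cite{Lin1972} and Hooley \cite{Hoo1981}, and sums of four squares of primes by Green and Peluse \cite{GP2026}. The earlier results known to us with $\Sigma<2$ rest on the theory of ternary quadratic forms. If three squares are not present from the outset, the third is supplied by a polynomial identity. Golubeva \cite{Gol2009} and Wooley \cite{Woo2013} obtain it from a pair of cubes, and Friedlander and Wooley \cite{FW2014}, in conditional work, obtain it from three biquadrates. Results for general exponents, such as those of Br\"udern and Wooley \cite{BW2024}, Chow and Dietmann \cite{CD2026} and Davidson \cite{Dav2026}, all have $\Sigma>2$. Our argument uses no identity among the higher powers.

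The idea is as follows. Form a set $\calU\subseteq[1,n/2]$ from the powers indexed by $\calI_1$, and a set $\calV\subseteq[1,Y]$ from the cube and the powers indexed by $\calI_2$. A sharp variance estimate on the interval $[n-Y,n]$ would show that only about $Y/|\calU|$ of its integers fail to be two squares plus an element of $\calU$. It would then suffice to have $|\calU||\calV|$ a little larger than $Y$. For $Y=n$ this is the condition $\Sigma>2$. But dividing $Y$ by $T$ divides $|\calV|$ by only about $T^{2/3}$, so any power saving in the length of the interval crosses the barrier.

This combines Linnik's dispersion method \cite{Lin1963} with diminishing ranges; compare \cite{BW2004} for variances in short intervals in Waring's problem. We estimate the variance in \S4, using the connection between correlations of sums of two squares and hyperbolic lattice points described by Iwaniec \cite[Chapter 12]{Iwa2002} and Chamizo \cite{Cha1999}. The resulting error term forces $|\calV|$ to be well above $n^{1/2}$, and this is why we need the cube. We also need $\calU$ and $\calV$ to be essentially as large as possible. That is ensured by a mean value estimate in \S3, proved by a matrix version of Vaughan's iterative method \cite{Vau1989}. The use of variables with a prescribed pattern of prime factors and a short free cofactor is taken from \cite{CD2026} and \cite{Dav2026}.

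We write $e(z)=e^{2\pi\ii z}$. Statements involving $\eps$ are asserted for every sufficiently small $\eps>0$. Implicit constants may depend on $\eps$, on the exponents and on the fixed parameters introduced below. A star on a sum over $a$ indicates that $1\le a\le q$ and $(a,q)=1$.

\section{Preliminary manoeuvres}
We assume \eqref{1.2} until the proof of Theorem \ref{theorem1.3} is complete. Then $\frac14\le\gam\le\frac13$ and $\sig_1>\frac{17}{56}$. Put $\sig=\min\{\sig_1,\frac12\}$. By \eqref{1.2}, and since $\frac23-\gam\le\frac5{12}<\frac37$, we can fix $\theta$ and $\kappa$ with
\begin{equation}\label{2.1}
\frac{51}{40+48\gam}<\theta<1\qquad\text{and}\qquad \theta(\tfrac23-\gam)<\kappa<\min\{\sig,\tfrac37\theta\}.
\end{equation}
As $\theta>\frac78$, we also have $\kappa<\theta-\frac12$. Let $\eta>0$ be sufficiently small in terms of these quantities, and let $N$ be an integer sufficiently large in terms of $\eta$. For large $n$, write
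$$X=n,\qquad Y=X^\theta,\qquad Q=X^\kappa.$$

It is convenient to regard $y_0,\ldots,y_s$ as independent random variables. Put $k_0=3$. Since $s\ge2$, there are $\del_0,\ldots,\del_s\in\{0,1\}$ with $n-\del_0-\cdots-\del_s\equiv1\mmod 4$. Let $M_0=\frac12Y^{1/3}$, and take $y_0=4t+\del_0$, with the integer $t$ uniformly distributed in $[1,M_0/4]$. For $i\ge1$, define $M_i$ by
$$2s(2M_i)^{(N+1)k_i}=\begin{cases}X,&\text{when $i\in\calI_1$,}\\ Y,&\text{when $i\in\calI_2$.}\end{cases}$$
Choose $N$ pairwise disjoint sets of primes $p\equiv1\mmod4$ in $(M_i,2M_i]$, each having $\gg M_i/\log M_i$ elements. Then take
\begin{equation}\label{2.2}
y_i=(4t+\del_i)p_1\cdots p_N,
\end{equation}
where $t\in[1,M_i/4]$ and one prime from each set are chosen uniformly and independently. The sums
$$U=\sum_{i\in\calI_1}y_i^{k_i}\qquad\text{and}\qquad V=y_0^3+\sum_{i\in\calI_2}y_i^{k_i}$$
satisfy $0<U\le X/2$ and $0<V\le Y$. Each lies in a fixed class modulo $4$, and $n-U-V\equiv1\mmod4$. The associated exponential sums are
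$$g_i(\alp)=\dbE\, e(\alp y_i^{k_i})\qquad\text{and}\qquad G_j(\alp)=\prod_{i\in\calI_j}g_i(\alp).$$

Let $r(m)$ count the solutions of $x_1^2+x_2^2=m$ in integers. Our aim is to prove that
\begin{equation}\label{2.3}
\dbE\, r(n-U-V)\gg1.
\end{equation}
Let $\chi$ be the non-principal character modulo $4$, and $c_q(m)$ Ramanujan's sum. For $m\equiv1\mmod4$ we approximate $r(m)$ by
$$r^\sharp(m)=2\pi\sum_{q\le Q}\chi(q)q^{-1}c_q(m).$$
Independence gives
\begin{equation}\label{2.4}
\dbE\, r^\sharp(n-U-V)=2\pi\sum_{q\le Q}B(q),
\end{equation}
where
$$B(q)=\frac{\chi(q)}{q}\sideset{}{^*}\sum_a g_0(a/q)G_1(a/q)G_2(a/q)e(-an/q).$$

The small moduli in \eqref{2.4} can be dealt with at once. Put $W=\min_iM_i^{1/3}$, so that $W$ exceeds a fixed positive power of $X$, and $W\le Q$. Write
$$S_k(q,a)=\sum_{x=1}^qe(ax^k/q),\qquad A(q)=\frac{\chi(q)}{q}\sideset{}{^*}\sum_a e(-an/q)\prod_{i=0}^s\frac{S_{k_i}(q,a)}{q}.$$
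If $q\le W$ is odd, then it is coprime to the primes in \eqref{2.2}. Hence $y_i$ runs over all residues modulo $q$ as $t$ runs over $q$ consecutive integers, and
$$g_i(a/q)=q^{-1}S_{k_i}(q,a)+O(q/M_i).$$
It follows that $B(q)=A(q)+O(qW^{-3})$ for all $q\le W$.

The function $A(q)$ is multiplicative. For $p\nmid a$ we have $S_k(p,a)\ll p^{1/2}$ and $S_k(p^h,a)\ll p^{h(1-1/k)}$, by \cite[Lemma 4.3 and Theorem 4.2]{Vau1997}. Since $s\ge2$ and $\frac13+\sig_1+\sig_2>\frac78$, these give $A(p)\ll p^{-3/2}$ and $A(p^h)\ll p^{-7h/8}$. Thus
\begin{equation}\label{2.5}
\sum_{h\ge1}p^{h/4}|A(p^h)|\ll p^{-5/4},
\end{equation}
and so $\sum_qq^{1/4}|A(q)|\ll1$. In particular, the series $\grS(n)=\sum_qA(q)$ converges absolutely, and
\begin{equation}\label{2.6}
\sum_{q\le W}B(q)=\grS(n)+O(W^{-1/4}).
\end{equation}

To bound $\grS(n)$ from below, fix an odd prime $p$. Let $\pi_h$ be the proportion of tuples $(z_0,\ldots,z_s)$ modulo $p^h$ with $\sum z_i^{k_i}\equiv n\mmod{p^h}$. Then $1=\pi_0\ge\pi_1\ge\cdots$, and comparing $z_0=0$ with $z_0=1$ shows that $\pi_1\le1-1/p$. Orthogonality gives $A(p^h)=\chi(p)^h(\pi_h-\pi_{h-1}/p)$ for $h\ge 1$. For even $H\ge2$ we therefore have
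$$\sum_{h=0}^HA(p^h)=\Bigl(1-\frac{\chi(p)}p\Bigr)\sum_{h=0}^{H-1}\chi(p)^h\pi_h+\pi_H\ge\Bigl(1-\frac1p\Bigr)(1-\pi_1)\ge\frac{p-1}{p^2}.$$
The Euler factor at $2$ is $1$, and \eqref{2.5} controls the factors at large primes. Hence
\begin{equation}\label{2.7}
\grS(n)\gg1,
\end{equation}
uniformly in $n$. It remains to bound the terms of \eqref{2.4} with $q>W$, and the error made in replacing $r$ by $r^\sharp$.

\section{Auxiliary estimates: mean values}
We first show that the $k$th moment of our exponential sums of degree $k$ has essentially the size of its diagonal contribution.

\begin{lemma}\label{lemma3.1}
Fix integers $k\ge3$ and $N\ge1$, and let $M$ be large. Let $\calP_1,\ldots,\calP_N$ be pairwise disjoint sets of primes in $(M,2M]$, and put
$$f(\alp)=\sum_{p_1\in\calP_1}\cdots\sum_{p_N\in\calP_N}e(\alp(p_1\cdots p_N)^k).$$
Then
$$\Bigl(\int_0^1|f(\alp)|^k\d\alp\Bigr)^{1/k}\ll_{k,N}M^{(N+k-2)/2}.$$
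\end{lemma}

\begin{proof}
The divisor bound shows that $\int_0^1|f|^4\d\alp\ll M^{2N+\eps}$, which settles the case $k=3$. Suppose then that $k\ge4$, and put $\vartheta=2/(k-2)$, so that $0<\vartheta\le1$.

For a rectangular matrix $\Phi$ write $|\Phi|=(\Phi^*\Phi)^{1/2}$. When $\Phi$ is a continuous function of $\alp$ with period $1$, and $u\ge1$, put
$$\|\Phi\|_u=\Bigl(\int_0^1\tr|\Phi(\alp)|^u\d\alp\Bigr)^{1/u}.$$
These norms obey the triangle inequality and H\"older's inequality. We also need the fact that, if $D(\alp)$ is positive semidefinite, then
\begin{equation}\label{3.1}
\|\Psi D\|_{k/2}\le\|\Psi\|_k^{1-\vartheta}\,\|\Psi D^{(k-2)/2}\|_2^{\vartheta}.
\end{equation}
To see this, fix $\alp$ and consider the analytic function $z\mapsto\Psi D^{z/\vartheta}$, the powers of $D$ being taken as zero on its kernel. On $\Re z=0$ its Schatten $k$-norm is at most that of $\Psi$. On $\Re z=1$ its Schatten $2$-norm is that of $\Psi D^{1/\vartheta}$. Since $(1-\vartheta)/k+\vartheta/2=2/k$, the three lines theorem for Schatten norms \cite[Chapter 2]{Sim2005} gives the pointwise form of \eqref{3.1}. H\"older's inequality in $\alp$ then gives \eqref{3.1} itself.

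For $0\le h\le N$, let $\calW_h$ be the set of products $p_1\cdots p_h$ with $p_i\in\calP_i$, so that $\calW_0=\{1\}$. Let $q_1$ be a product of the $k$th powers of $a$ distinct primes in $(M,2M]$, and let $q_2$ be a similar product over $b$ primes. Given a set $\calX\subseteq\calW_h$ of integers coprime to $q_1q_2$, define a matrix $\Phi=\Phi(\alp;q_1,q_2,\calX)$, with rows indexed by $u$ modulo $q_1$ and columns by $v$ modulo $q_2$, by
$$\Phi_{u,v}=\sum_{\substack{x\in\calX\\ x^k\equiv u\mmod{q_1}\\ x^k\equiv v\mmod{q_2}}}e(\alp x^k).$$
Let $K(a,b,h)$ be the maximum of $\|\Phi\|_k$ over all such $q_1$, $q_2$ and $\calX$. Transposition shows that $K(a,b,h)=K(b,a,h)$. We must estimate $K(0,0,N)$.

Suppose that $h\ge1$, and let $p$ run over the primes of $\calP_h$ that divide some element of $\calX$. There are at most $M$ of these, and none divides $q_1q_2$. Let $\Phi_p$ be the part of $\Phi$ with $p\mid x$, and put $\Psi_p=\Phi-\Phi_p$. Then $\Phi=\sum_p\Phi_p$, whence
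$$\Phi\Phi^*=\sum_p\Phi_p\Phi_p^*+\sum_p\Psi_p\Phi_p^*.$$
The matrices $\Psi_p\Phi_p^*$ and $\Psi_p|\Phi_p|$ have the same non-zero singular values, and therefore
\begin{equation}\label{3.2}
\|\Phi\|_k^2=\|\Phi\Phi^*\|_{k/2}\le\sum_p\|\Phi_p\|_k^2+\sum_p\bigl\|\Psi_p|\Phi_p|\bigr\|_{k/2}.
\end{equation}
Up to permutations of rows and columns, we have $\Phi_p(\alp)=\Phi(p^k\alp;q_1,q_2,\calX')$, where $\calX'=\{x:px\in\calX\}\subseteq\calW_{h-1}$. Thus $\Phi_p$ has period $p^{-k}$, and
\begin{equation}\label{3.3}
\|\Phi_p\|_k\le K(a,b,h-1),\qquad \|\Psi_p\|_k\le K(a,b,h).
\end{equation}

The entries of $\Psi_p^*\Psi_p$ are sums of $e(\alp(y^k-x^k))$ over pairs with $x^k\equiv y^k\mmod{q_1}$. Averaging over translates of $\alp$ by multiples of $p^{-k}$ imposes the same congruence modulo $p^k$. Hence
$$p^{-k}\sum_{t=1}^{p^k}(\Psi_p^*\Psi_p)(\alp+t/p^k)=(\Xi_p^*\Xi_p)(\alp),$$
where $\Xi_p=\Phi(\alp;q_1p^k,q_2,\calX\setminus p\dbZ)$. By the periodicity of $\Phi_p$ and H\"older's inequality, we deduce that
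\begin{align*}
\bigl\|\Psi_p|\Phi_p|^{(k-2)/2}\bigr\|_2^2&=\int_0^1\tr\bigl(\Psi_p^*\Psi_p|\Phi_p|^{k-2}\bigr)\d\alp\\
&=\int_0^1\tr\bigl(\Xi_p^*\Xi_p|\Phi_p|^{k-2}\bigr)\d\alp\le K(a+1,b,h)^2\|\Phi_p\|_k^{k-2}.
\end{align*}
Together with \eqref{3.1}, \eqref{3.2} and \eqref{3.3}, this bounds $K(a,b,h)$ in terms of $K(a,b,h-1)$ and $K(a+1,b,h)$. We always enlarge the smaller of $a$ and $b$. On writing $K_j(h)=K(\lfloor j/2\rfloor,\lceil j/2\rceil,h)$ and using symmetry, we obtain
$$K_j(h)^2\le MK_j(h-1)^2+MK_j(h)^{1-\vartheta}K_{j+1}(h)^\vartheta K_j(h-1).$$
Now put $L_j(h)=M^{j(k-2)/4-h/2}K_j(h)$. Since $\vartheta(k-2)/4=\frac12$, the powers of $M$ cancel, leaving
$$L_j(h)^2\le L_j(h-1)^2+L_j(h)^{1-\vartheta}L_{j+1}(h)^\vartheta L_j(h-1).$$
Consequently
\begin{equation}\label{3.4}
L_j(h)\le2\max\{L_j(h-1),L_{j+1}(h)\}\qquad(h\ge1).
\end{equation}

Start from $(j,h)=(0,N)$, and apply \eqref{3.4} for as long as $k\lfloor j/2\rfloor<h$. This condition implies $jk-2h<k$. After at most $3N$ steps we therefore reach a pair $(j,h)$ with
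$$L_0(N)\ll L_j(h),\qquad k\lfloor j/2\rfloor\ge h,\qquad jk-2h<2k.$$
For this pair both moduli are at least $M^h$, while the elements of $\calX$ are at most $(2M)^h$. A reduced residue has $O(1)$ $k$th roots to either modulus, so each row and column of $\Phi$ involves $O(1)$ elements of $\calX$. By Schur's test the operator norm of $\Phi(\alp)$ is $O(1)$, and its rank is at most $|\calX|\le M^h$. Hence $K_j(h)\ll M^{h/k}$, and
$$L_j(h)\ll M^{(k-2)(jk-2h)/(4k)}\le M^{(k-2)/2}.$$
Since $K(0,0,N)=M^{N/2}L_0(N)$, the lemma follows.
\end{proof}

\begin{lemma}\label{lemma3.2}
We have
\begin{equation}\label{3.5}
\int_0^1|G_1|^2\d\alp\ll X^{\eta-\sig},\qquad \int_0^1|G_1|^4\d\alp\ll X^{\eta-1/2},
\end{equation}
and
\begin{equation}\label{3.6}
\int_0^1|G_2|^2\d\alp\ll X^\eta Y^{-\gam},\qquad \int_0^1|g_0G_2|^2\d\alp\ll X^\eta Y^{-1/3-\gam}.
\end{equation}
\end{lemma}

\begin{proof}
Put $Z_1=X$ and $Z_2=Y$, and let $i\in\calI_j$. Apply Lemma \ref{lemma3.1} for each value of $t$ in \eqref{2.2}, and average over $t$. As $N$ is large, we find that
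$$\|g_i\|_{k_i}\ll M_i^{(k_i-N)/2}\ll X^{\eta/(4s)}Z_j^{-1/(2k_i)}.$$
Let $u\in\{2,4\}$ and $v=\min\{u,1/\sig_j\}$. Since $|G_j|\le1$ and $\sum_{i\in\calI_j}v/k_i\le1$, H\"older's inequality gives
$$\int_0^1|G_j|^u\d\alp\le\int_0^1|G_j|^v\d\alp\le\prod_{i\in\calI_j}\|g_i\|_{k_i}^v\ll X^\eta Z_j^{-v\sig_j/2}.$$
On recalling that $\sig_1>\frac14$, we obtain the first three estimates.

The last integral is the probability that two independent copies of $V$ are equal. The event that they are equal and have the same cube has probability $\ll Y^{-1/3}\int_0^1|G_2|^2\d\alp$. If the cubes differ, the remaining variables determine their difference, leaving $O(Y^\eps)$ choices for the pair of cubes. This event has probability $O(Y^{\eps-2/3})$, which is acceptable because $\gam\le\frac13$.
\end{proof}

\section{Auxiliary estimates: two squares in short intervals}
Let $u_1,u_2,\ldots$ be an orthonormal basis of Hecke--Maass cusp forms for ${\rm SL}_2(\dbZ)$. Denote their Laplace eigenvalues by $\frac14+t_j^2$, where $t_j>2$, and their normalised Hecke eigenvalues by $\lambda_j(l)$. The following known consequence of functoriality serves in place of the Ramanujan conjecture. We include the short proof; compare Li \cite{Li2010} for the uniformity in $t_j$.

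\begin{lemma}\label{lemma4.1}
We have $\sum_{l\le X}|\lambda_j(l)|^8\ll X^{1+\eps}t_j^\eps$.
\end{lemma}

\begin{proof}
Write $\lambda_j(p)=\alp_p+\alp_p^{-1}$ and $\beta_p=\max\{|\alp_p|,|\alp_p|^{-1}\}$. Then $|\lambda_j(p^h)|\le(h+1)\beta_p^h$, and $\beta_p\le p^{7/64}$ by the theorem of Kim and Sarnak \cite[Appendix 2]{Kim2003}. Since $\beta_p^8/p\le2^{-1/8}$, there is an absolute constant $C$ with
\begin{equation}\label{4.1}
\sum_{l\ge1}|\lambda_j(l)|^8l^{-1-\eps}\le\exp\Bigl(C\sum_p\beta_p^8p^{-1-\eps}\Bigr).
\end{equation}
If $\beta_p>1$ then $\alp_p$ is real and $\lambda_j(p^4)\ge\beta_p^4$. In all cases, therefore, $\beta_p^8\le1+\lambda_j(p^4)^2$.

The symmetric fourth power $\Pi$ of $u_j$ is a cuspidal automorphic representation of ${\rm GL}_5$, by \cite{Kim2003} and \cite{KS2002}. The Dirichlet series $-(L'/L)(z,\Pi\times\widetilde\Pi)$ has non-negative coefficients, that at $p$ being $\lambda_j(p^4)^2\log p$. At $z=1+\eps$, every zero makes a contribution of negative real part to its partial fraction expansion \cite[Theorem 5.6]{IK2004}, while the poles and gamma factors contribute $O_\eps(\log t_j)$. Thus
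$$\sum_p\lambda_j(p^4)^2p^{-1-\eps}\log p\ll_\eps\log t_j.$$
For any $P\ge2$, the sum over $p$ in \eqref{4.1} is consequently at most $P+O_\eps(1+\log t_j/\log P)$. Taking $P$ large in terms of $\eps$ bounds \eqref{4.1} by $O(t_j^\eps)$, as required.
\end{proof}

In the rest of this section, $v=v_1+v_2\ii$ runs over $\{0,1,\ii,1+\ii\}$. For $h\in\dbZ$, let $\rho_v(h)$ be the number of $\xi\in\dbZ[\ii]$ with
$$\xi\equiv v\mmod2\qquad\text{and}\qquad|\xi|^2=4h+|v|^2.$$
Equivalently, $\rho_v(h)$ counts the integral solutions of $F_v(z_1,z_2)=h$, where $F_v=z_1^2+v_1z_1+z_2^2+v_2z_2$. Note that $r(4h+1)=2\rho_1(h)$. We include the other values of $v$ so that only the full modular group will appear.

Fix a smooth function $\omega:\dbR\to[0,1]$ that equals $1$ on $[-2,2]$ and vanishes outside $[-3,3]$. Put
$$T=X/Y,\qquad I=\frac Y4\int_\dbR\omega(u)\d u,\qquad \omega_v(h;x)=\omega\Bigl(\frac{4h+|v|^2-x}{Y}\Bigr).$$
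For an integer $l\ge0$ and a real number $x$ with
\begin{equation}\label{4.2}
X/2\le x\le x+4l\le X,
\end{equation}
define
$$C(l,x)=\sum_v\sum_h\rho_v(h)\rho_v(h+l)\omega_v(h;x).$$

\begin{lemma}\label{lemma4.2}
There are numbers $w_j\ge0$, depending only on $j$ and $T$, such that $\sum_jw_jt_j^\eps\ll T^\eps$ and, whenever $l\ge1$ and \eqref{4.2} holds,
$$C(l,x)=24I\sum_{d\mid l}\frac1d+O\Bigl(X^{1+\eps}Y^{-1/2}\Bigl(1+\sum_jw_j|\lambda_j(l)|\Bigr)\Bigr).$$
\end{lemma}

\begin{proof}
The sum $C(l,x)$ counts pairs of Gaussian integers $\xi\equiv\zeta\mmod2$ with $|\xi|^2-|\zeta|^2=4l$, each with weight $\omega((|\zeta|^2-x)/Y)$. The formulae
$$\xi=(a+d)+(b-c)\ii,\qquad \zeta=(a-d)+(b+c)\ii$$
put these pairs in bijection with the integral matrices $g=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$ of determinant $l$. The invariant $u(z,w)=|z-w|^2/(4\Im z\Im w)$ on the upper half-plane satisfies $u(g\ii,\ii)=|\zeta|^2/(4l)$. Hence
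$$C(l,x)=\sum_{\det g=l}\phi(u(g\ii,\ii)),\qquad\text{where}\quad\phi(u)=\omega\Bigl(\frac{4lu-x}Y\Bigr).$$

The Selberg transform of $\phi$ is
$$\widehat\phi(t)=4\pi\int_0^\infty\phi(u)\Omega_t(u)\d u,$$
where $\Omega_t(u)$ is the Legendre function $P_{-1/2+\ii t}(1+2u)$. Apply the $l$th Hecke operator to the spectral expansion of the automorphic kernel \cite[Theorem 7.4 and \S8.5]{Iwa2002}. Allowing for the two matrices $\pm g$, we obtain
\begin{align}
\tfrac12C(l,x)={}&\frac3\pi\widehat\phi(\ii/2)\sum_{d\mid l}d+l^{1/2}\sum_j\widehat\phi(t_j)\lambda_j(l)|u_j(\ii)|^2\notag\\
&+\frac{l^{1/2}}{4\pi}\int_\dbR\widehat\phi(t)\sum_{ad=l}(a/d)^{\ii t}\,|E(\ii,\tfrac12+\ii t)|^2\d t,\label{4.3}
\end{align}
where $E$ is the Eisenstein series. Since $\widehat\phi(\ii/2)=4\pi I/l$, the first term gives the stated main term.

Put $L=X/l$. By \eqref{4.2}, the function $\phi$ is supported on an interval of length $O(L/T)$ on which $u\asymp L$ and $u\ge\frac12$. Moreover $\phi^{(m)}\ll_m(T/L)^m$. Write $1+2u=\cosh R$. For real $t$, Mehler's formula reads
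$$\Omega_t(u)=\frac{\sqrt2}\pi\int_0^R\frac{\cos(tw)}{\sqrt{\cosh R-\cosh w}}\d w.$$
The denominator is monotonic, and $\cosh R-\cosh w\gg e^R\min\{1,R-w\}$. When $|t|\le1$ we estimate trivially. Otherwise we do so only for $R-w\le1/|t|$, and use the second mean value theorem on the remaining range. This yields
$$\Omega_t(u)\ll L^{-1/2}(1+|t|)^{-1/2}\log X$$
on the support of $\phi$. The operator $D=\frac{\rm d}{{\rm d}u}u(u+1)\frac{\rm d}{{\rm d}u}$ satisfies $D\Omega_t=-(\frac14+t^2)\Omega_t$ and $D^2\phi\ll T^4$. Integrating by parts when $|t|>T$, we conclude that
$$l^{1/2}\widehat\phi(t)\ll X^{1/2}T^{-1}H(t)\log X,\qquad H(t)=(1+|t|)^{-1/2}(1+|t|/T)^{-4}.$$

Finally, by \cite[Proposition 7.2]{Iwa2002}, for $S\ge1$ one has
$$\sum_{t_j\le S}|u_j(\ii)|^2+\int_{-S}^S|E(\ii,\tfrac12+\ii t)|^2\d t\ll S^2.$$
Dyadic summation shows that the numbers $w_j=T^{-3/2}H(t_j)|u_j(\ii)|^2$ satisfy $\sum_jw_jt_j^\eps\ll T^\eps$, and that the last term of \eqref{4.3} is $O(X^{1/2+\eps}T^{1/2})$. Since $X^{1/2}T^{1/2}=XY^{-1/2}$, the lemma follows.
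\end{proof}

We can now estimate the variance. For $m\equiv U+1\mmod4$, write
$$\Delta(m)=\dbE\bigl(r(m-U)-r^\sharp(m-U)\bigr).$$
The next proof uses nothing about $U$ except that it lies in $[0,X/2]$ and in a single class modulo $4$.

\begin{lemma}\label{lemma4.3}
With $m$ restricted to the above class modulo $4$, we have
$$\sum_{X-Y\le m\le X}\Delta(m)^2\ll X^\eps\biggl(Y\int_0^1|G_1|^2\d\alp+\frac YQ+\frac X{Y^{1/2}}\Bigl(X\int_0^1|G_1|^4\d\alp\Bigr)^{1/8}\biggr).$$
\end{lemma}

\begin{proof}
For $(a,q)=1$, put
$$\Gamma_v(a/q)=q^{-2}\sum_{z_1=1}^q\sum_{z_2=1}^qe(aF_v(z_1,z_2)/q),$$
and define the real-valued functions
$$\rho_v^\sharp(h)=\pi\sum_{q\le Q}\sideset{}{^*}\sum_a\Gamma_v(a/q)e(-ah/q),\qquad \rho_v^\flat=\rho_v-\rho_v^\sharp.$$
When $q$ is odd, completing the square gives $\Gamma_1(a/q)=\chi(q)q^{-1}e(-a\overline4/q)$. When $q$ is even, $\Gamma_1(a/q)$ vanishes, as one sees by shifting $z_1$ by $q/2$ if $4\mid q$, and $z_2$ by $q/2$ otherwise. Hence $r^\sharp(4h+1)=2\rho_1^\sharp(h)$. Also,
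$$\sum_{b=0}^1\Bigl|\sum_{z=1}^qe(a(z^2+bz)/q)\Bigr|^2=q\sum_{\substack{0\le d<q\\ q\mid2d}}\ \sum_{b=0}^1e(a(d^2+bd)/q)=2q,$$
because the terms with $d=q/2$ cancel. It follows that
\begin{equation}\label{4.4}
\sum_v|\Gamma_v(a/q)|^2=4q^{-2}.
\end{equation}

Let $C^\flat(l,x)$ be defined like $C(l,x)$, with $\rho_v^\flat$ in place of $\rho_v$. Suppose that $X/2\le x\le X$. The function $\omega_v(F_v(z_1,z_2);x)$ on $\dbR^2$ has integral $\pi I$, support of area $O(Y)$, and derivatives of order $m$ that are $O_m((X^{1/2}/Y)^m)$. Since $\kappa<\theta-\frac12$, Poisson summation in residue classes modulo $q\le Q$ gives
$$\sum_h\rho_v(h)e(ah/q)\omega_v(h;x)=\pi I\,\Gamma_v(a/q)+O(X^{-10}).$$
This applies also with $x+4l$ in place of $x$, when \eqref{4.2} holds. Next, distinct fractions with denominators at most $Q$ are at least $Y^{-6/7}$ apart modulo $1$. Poisson summation therefore shows that
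$$\sum_he((a/q-a'/q')h)\omega_v(h;x)$$
is $I+O(X^{-10})$ when $a/q=a'/q'$, and $O(X^{-10})$ otherwise.

These formulae and \eqref{4.4} evaluate the three correlations involving $\rho_v^\sharp$ in the expansion of $C^\flat(l,x)$. All three have the same main term, and we obtain
\begin{equation}\label{4.5}
C^\flat(l,x)=C(l,x)-4\pi^2I\sum_{q\le Q}\frac{c_q(l)}{q^2}+O(1).
\end{equation}
In particular, $C^\flat(0,x)\ll X^\eps Y$. For $l\ge1$ we have
$$4\pi^2\sum_{q=1}^\infty\frac{c_q(l)}{q^2}=24\sum_{d\mid l}\frac1d,\qquad \sum_{q>Q}\frac{|c_q(l)|}{q^2}\le\sum_{q>Q}\frac{(q,l)}{q^2}\ll\frac{l^\eps}Q.$$
Thus \eqref{4.5} and Lemma \ref{lemma4.2} give
\begin{equation}\label{4.6}
C^\flat(l,x)\ll X^\eps YQ^{-1}+X^{1+\eps}Y^{-1/2}\Bigl(1+\sum_jw_j|\lambda_j(l)|\Bigr)\qquad(l\ge1).
\end{equation}

Now write $U=4U_1+d$, with $d\in\{0,1,2,3\}$ fixed, and let $U_2$ be an independent copy of $U_1$. If $m=4h+1+d$, then $\Delta(m)=2\dbE\rho_1^\flat(h-U_1)$. By positivity,
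$$\sum_{X-Y\le m\le X}\Delta(m)^2\le4\sum_v\sum_h\bigl(\dbE\rho_v^\flat(h-U_1)\bigr)^2\omega_v(h;X)=4\,\dbE\,C^\flat(l,x),$$
where $l=|U_1-U_2|$ and $x=X-4\max\{U_1,U_2\}$. These satisfy \eqref{4.2}. Let $\nu(l)=\dbP(|U_1-U_2|=l)$. Orthogonality shows that
$$\nu(0)=\int_0^1|G_1|^2\d\alp\qquad\text{and}\qquad\sum_l\nu(l)^2\le4\int_0^1|G_1|^4\d\alp.$$
The contribution of $l=0$ is therefore acceptable. Since $\nu$ is a probability measure, the inequalities of H\"older and Cauchy combine with Lemma \ref{lemma4.1} to give
\begin{align*}
\sum_{l\ge1}\nu(l)|\lambda_j(l)|&\le\Bigl(\sum_l\nu(l)^2\Bigr)^{1/8}\Bigl(\sum_{l\le X}|\lambda_j(l)|^8\Bigr)^{1/8}\\
&\ll(Xt_j)^\eps\Bigl(X\int_0^1|G_1|^4\d\alp\Bigr)^{1/8}.
\end{align*}
Moreover $X\int_0^1|G_1|^4\d\alp\gg1$, as $\nu$ is supported in $[0,X]$. Averaging \eqref{4.6} against $\nu$, and using $\sum_jw_jt_j^\eps\ll X^\eps$, completes the proof.
\end{proof}

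\section{The core analysis}
We first complete the evaluation of \eqref{2.4}, by a pruning argument of the kind introduced by Br\"udern \cite{Bru1988}.

\begin{lemma}\label{lemma5.1}
For some $\tau>0$ we have
$$\dbE\,r^\sharp(n-U-V)=2\pi\grS(n)+O(X^{-\tau}).$$
\end{lemma}

\begin{proof}
Let $W\le R\le Q$. The quantity $q^{-1}\sum_{a=1}^q|G_j(a/q)|^2$ is the probability that $q$ divides the difference of two independent copies of $\sum_{i\in\calI_j}y_i^{k_i}$. A non-zero difference has $O(X^\eps)$ divisors, so
$$\sum_{q\le2R}\frac1q\sum_{a=1}^q|G_j(a/q)|^2\ll X^\eps+R\int_0^1|G_j|^2\d\alp.$$
By Lemma \ref{lemma3.2}, this is $O(X^\eps)$ when $j=1$, since $\kappa<\sig$. When $j=2$ it is $O(X^\eps+X^\eta RY^{-1/4})$.

Suppose that $q$ is odd and $(a,q)=1$. Then $(4t+\del_0)^3\equiv64(t+\overline4\del_0)^3\mmod q$, so $g_0(a/q)$ is an average of $e(64az^3/q)$ over an interval of length $\asymp Y^{1/3}$. By \cite[Theorem 4.1]{Vau1997}, the sum over any $Z$ consecutive integers $z$ equals $Zq^{-1}S_3(q,64a)+O(q^{1/2+\eps})$. Hence
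$$g_0(a/q)\ll q^{-1/3}+q^{1/2+\eps}Y^{-1/3}.$$
Cauchy's inequality and the bound $R\le Y^{3/7}$ now yield
\begin{align*}
\sum_{R<q\le2R}|B(q)|&\ll X^\eps(R^{-1/3}+R^{1/2}Y^{-1/3})(1+X^\eta R^{1/2}Y^{-1/8})\\
&\ll X^\eps W^{-1/3}+X^{\eta+\eps}Y^{-5/168}.
\end{align*}
Sum over dyadic values of $R$, and recall \eqref{2.4} and \eqref{2.6}.
\end{proof}

\begin{lemma}\label{lemma5.2}
For some $\tau>0$ we have
$$\dbE\,r(n-U-V)=\dbE\,r^\sharp(n-U-V)+O(X^{-\tau}).$$
\end{lemma}

\begin{proof}
The difference of the two expectations is $\sum_m\dbP(V=n-m)\Delta(m)$, where $m$ ranges as in Lemma \ref{lemma4.3}. By Cauchy's inequality, its square is at most
$$\int_0^1|g_0G_2|^2\d\alp\ \sum_{X-Y\le m\le X}\Delta(m)^2.$$
By Lemmata \ref{lemma3.2} and \ref{lemma4.3}, this is
\begin{align*}
&\ll X^{3\eta}Y^{-1/3-\gam}\bigl(YX^{-\sig}+YQ^{-1}+X^{17/16}Y^{-1/2}\bigr)\\
&\ll X^{3\eta}\bigl(X^{\theta(2/3-\gam)-\kappa}+X^{17/16-\theta(5/6+\gam)}\bigr).
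\end{align*}
Both exponents inside the last bracket are negative by \eqref{2.1}, and $\eta$ is small in terms of them.
\end{proof}

Lemmata \ref{lemma5.1} and \ref{lemma5.2}, together with \eqref{2.7}, establish \eqref{2.3}. It remains to discard the representations with $x_1x_2=0$. For each value of $U$, there are $O(Y^{1/2})$ integers $w\in[1,Y]$ for which $n-U-w$ is a square. By Cauchy's inequality and \eqref{3.6}, the probability that $V$ is one of them is
$$\ll(Y^{1/2}X^\eta Y^{-7/12})^{1/2}=o(1).$$
Hence, for large $n$, some value of $n-U-V$ is a sum of two positive squares. This proves Theorem \ref{theorem1.3}.

For Theorem \ref{theorem1.2}, place $\lceil k/3\rceil$ indices in $\calI_2$ and the rest in $\calI_1$. Then $\gam=\frac13$ and $\sig_1>\frac{107}{168}-\frac13=\frac{17}{56}$, so \eqref{1.2} holds.

Finally, the hypothesis of Theorem \ref{theorem1.1} gives, for any partition,
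\begin{equation}\label{5.1}
\sig_1+\sig_2\ge\frac23-\frac1{125}>\frac{137}{208}.
\end{equation}
Choose a partition in which $\sig_2$ is least, subject to $\sig_2\ge\frac14$. The function
$$\gam+\frac{17(2-3\gam)}{40+48\gam}$$
is convex on $[\frac14,\frac13]$, with values $\frac{137}{208}$ and $\frac{107}{168}$ at the endpoints. Thus \eqref{5.1} implies \eqref{1.2} whenever $\sig_2\le\frac13$.

Suppose instead that $\sig_2>\frac13$ and that \eqref{1.2} fails, so that $\sig_1\le\frac{17}{56}$. By minimality, no $k_i$ equals $3$ or $4$. Also $\sig_1<\frac14$, since otherwise we could interchange $\calI_1$ and $\calI_2$. Then \eqref{5.1} gives $\sig_2>\frac25$, so $\calI_2$ has at least three elements. Removing an index of largest exponent from $\calI_2$ leaves a reciprocal sum of at least $\frac23\sig_2>\frac14$, contrary to minimality. So \eqref{1.2} holds in every case, and Theorem \ref{theorem1.1} follows.

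\begin{thebibliography}{99}

\bibitem{Bru1988} J. Br\"udern, \emph{A problem in additive number theory}, Math. Proc. Cambridge Philos. Soc. \textbf{103} (1988), 27--33.

\bibitem{BW2004} J. Br\"udern and T. D. Wooley, \emph{Additive representation in short intervals, I: Waring's problem for cubes}, Compos. Math. \textbf{140} (2004), 1197--1220.

\bibitem{BW2024} J. Br\"udern and T. D. Wooley, \emph{Partitio Numerorum: sums of squares and higher powers}, arXiv:2402.09537.

\bibitem{Cha1999} F. Chamizo, \emph{Correlated sums of $r(n)$}, J. Math. Soc. Japan \textbf{51} (1999), 237--252.

\bibitem{CD2026} S. Chow and R. Dietmann, \emph{A linear bound in Waring's problem}, arXiv:2611.29821.

\bibitem{Dav2026} M. Davidson, \emph{Linear bounds and restricted moments in Waring's problem}, arXiv:2611.38306.

\bibitem{FW2014} J. B. Friedlander and T. D. Wooley, \emph{On Waring's problem: two squares and three biquadrates}, Mathematika \textbf{60} (2014), 153--165.

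\bibitem{Gol2009} E. P. Golubeva, \emph{A bound for the representability of large numbers by ternary quadratic forms and nonhomogeneous Waring equations}, J. Math. Sci. (N.Y.) \textbf{157} (2009), 543--552.

\bibitem{GP2026} B. Green and S. Peluse, \emph{Sums of four squares of primes}, arXiv:2612.18845.

\bibitem{Hoo1981} C. Hooley, \emph{On Waring's problem for two squares and three cubes}, J. Reine Angew. Math. \textbf{328} (1981), 161--207.

\bibitem{Iwa2002} H. Iwaniec, \emph{Spectral methods of automorphic forms}, 2nd ed., American Mathematical Society, Providence, RI, 2002.

\bibitem{IK2004} H. Iwaniec and E. Kowalski, \emph{Analytic number theory}, American Mathematical Society, Providence, RI, 2004.

\bibitem{Kim2003} H. H. Kim, \emph{Functoriality for the exterior square of ${\rm GL}_4$ and the symmetric fourth of ${\rm GL}_2$}, with appendices by D. Ramakrishnan and by H. H. Kim and P. Sarnak, J. Amer. Math. Soc. \textbf{16} (2003), 139--183.

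\bibitem{KS2002} H. H. Kim and F. Shahidi, \emph{Cuspidality of symmetric powers with applications}, Duke Math. J. \textbf{112} (2002), 177--197.

\bibitem{Li2010} X. Li, \emph{Upper bounds on $L$-functions at the edge of the critical strip}, Int. Math. Res. Not. (2010), no. 4, 727--755.

\bibitem{Lin1963} Ju. V. Linnik, \emph{The dispersion method in binary additive problems}, American Mathematical Society, Providence, RI, 1963.

\bibitem{Lin1972} Ju. V. Linnik, \emph{Additive problems involving squares, cubes and almost primes}, Acta Arith. \textbf{21} (1972), 413--422.

\bibitem{LM2015} X. L\"u and Q. Mu, \emph{Exceptional sets in Waring's problem: two squares, two cubes and two sixth powers}, Taiwanese J. Math. \textbf{19} (2015), 1359--1368.

\bibitem{Sim2005} B. Simon, \emph{Trace ideals and their applications}, 2nd ed., American Mathematical Society, Providence, RI, 2005.

\bibitem{Vau1989} R. C. Vaughan, \emph{A new iterative method in Waring's problem}, Acta Math. \textbf{162} (1989), 1--71.

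\bibitem{Vau1997} R. C. Vaughan, \emph{The Hardy--Littlewood method}, 2nd ed., Cambridge University Press, Cambridge, 1997.

\bibitem{Woo2013} T. D. Wooley, \emph{On Waring's problem: some consequences of Golubeva's method}, J. London Math. Soc. (2) \textbf{88} (2013), 699--715.

\bibitem{Woo2014} T. D. Wooley, \emph{On Waring's problem: two squares, two cubes and two sixth powers}, Q. J. Math. \textbf{65} (2014), 305--317.

\end{thebibliography}

\end{document}
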